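\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage{mathptmx}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\RR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\hK}{\hat K}
\newcommand{\hU}{\hat U}
\newcommand{\hM}{\hat M}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\title[Mean-convex surfaces through singularities]{Moving mean-convex surfaces
through singularities by arbitrary curvature functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A mean-convex surface moving by a strictly monotone, homogeneous degree one
function of its principal curvatures can be followed through all of its
singularities, and each of these is spherical or cylindrical. The surface is
smooth at almost every time, the arrival time is $C^{1,1}$, and the only
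non-compact blow-up limits are planes, round cylinders and translating bowls.
The speed need not be concave, convex or inverse-concave. The proof uses
neither a monotonicity formula nor a differential Harnack inequality.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The singularities of mean-convex surfaces under the mean curvature flow are
well understood. Huisken and Sinestrari \cite{HS} showed that regions of high
curvature are almost convex. White \cite{W1,W2} followed the weak solution
through all singular times, and proved that its singularities are spherical or
cylindrical and form a set of dimension at most one. Haslhofer and Kleiner
\cite{HK} gave a second proof, based on the non-collapsing estimate of
\cite{SW,A3}. Colding and Minicozzi \cite{CM} bounded the second derivatives of
the arrival time, and Brendle and Choi \cite{BC} showed that the non-compact
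singularity models are cylinders and bowls.

Parts of this theory are known for other speeds of degree one. Andrews,
Langford and McCoy \cite{ALM1} proved interior non-collapsing for concave
speeds and exterior non-collapsing for convex ones. Brendle and Huisken
\cite{BH} constructed a flow with surgery for a particular concave speed.
Cogo, Lynch and Vi\v{c}\'anek Mart\'inez \cite{CLV} extended the result of
\cite{BC} to speeds which are convex, or concave and inverse-concave. Sheng and
Zhu \cite{SZ} recently proved non-collapsing without concavity for ancient
solutions which are known to be convex and to sweep out all of space.

For surfaces there is evidence that no condition on the second derivatives of
the speed is needed. Andrews \cite{A1} showed that convex surfaces contract to
round points for every speed of degree one, and the estimate of \cite{HS} was
extended to all such speeds in \cite{ALM2}, up to the first singular time.
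These results leave open what the singularities of a non-convex surface are,
and what happens after the first one. We answer both questions:

\begin{theorem}\label{thm:main}
Let $F$ be a smooth symmetric function on $\RR^2\setminus\{0\}$ with positive
derivative in each argument, such that $F(\lambda\kappa)=\lambda F(\kappa)$ for
all real $\lambda\neq0$. Let $K_0\subset\RR^3$ be a compact region whose
boundary $M_0$ is smooth with positive mean curvature, and let $M_t$ be the
weak (level set) solution of
\begin{equation}\label{eq:flow}
\frac{\partial x}{\partial t}=-F(\kappa_1,\kappa_2)\,\nu
\end{equation}
starting from $M_0$, where $\nu$ is the outward normal and
$\kappa_1\le\kappa_2$ are the principal curvatures. Then $M_t=\{u=t\}$ for a
function $u\in C^{1,1}(K_0)$ which is smooth away from its critical set $S$,
and the following hold.
\begin{enumerate}
\item[(i)] At every point outside $S$ the surface $M_t$ is touched from inside
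and from outside by balls of radius $\delta/F$, and its second fundamental form
$h$ satisfies
\[
|\nabla^kh|\le C_kF^{k+1},\qquad \kappa_1\ge-\eps F-C_\eps
\]
for all $k\ge0$ and $\eps>0$. The positive constants $\delta$, $C_k$, $C_\eps$
are independent of the point and time.
\item[(ii)] Every blow-up limit about points $x_i\in M_{t_i}$ with
$\inf t_i>0$ is a stationary plane, a shrinking round cylinder, a bowl (a
convex, rotationally symmetric entire graph moving by translation), or a family
of closed strictly convex surfaces contracting to a round point. Before the
limit becomes extinct, the convergence has multiplicity one. It is in $C^2$ in
the first case and smooth in the others.
\item[(iii)] Every tangent flow at a point of $S$ is a shrinking round sphere
or cylinder.
\item[(iv)] The set $\{(x,u(x)):x\in S\}$ has parabolic Hausdorff dimension at
most $1$. In particular $M_t$ is smooth for all $t$ outside a closed set of
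dimension at most $1/2$.
\end{enumerate}
\end{theorem}

Allowing $\lambda<0$ means that the motion does not depend on the choice of
normal. This is no restriction on a positive speed prescribed for mean-convex
surfaces, such as $H+|h|$: see Section \ref{sec:remarks}.

The usual tools are missing in this generality. There is no monotonicity
formula and no Brakke regularity theorem. The two-point maximum principle and
the differential Harnack inequality require concavity conditions. Estimates for
smooth solutions cannot be carried past singularities by elliptic
regularization, since this adds a dimension and the second derivative estimate
of \cite{A2} is known only in two space variables. We therefore work directly
with the viscosity solution.

The overall plan is White's: classify the stationary limits, exclude planes of
multiplicity two, and obtain convexity from a strong maximum principle, which
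here comes from the computation in \cite{A1}. There are two main new
ingredients. The first is an area estimate written in terms of the distance
function (Proposition \ref{prop:area}). It survives passage to weak limits, and
gives rigidity statements which take the place of the monotonicity formula. The
second is a Liouville theorem for the linearized flow (Proposition
\ref{prop:bowl}), which shows without a differential Harnack inequality that
the remaining non-compact limits translate.

\section{Notation and preliminary results}\label{sec:prelim}

We regard $F$ also as a Lipschitz function of symmetric $2\times2$ matrices,
smooth away from zero, with derivative $\dot F^{ij}$. Choose $\Lambda$ with
$\Lambda^{-1}\le\partial F/\partial\kappa_i\le\Lambda$. Since $F$ is odd and
symmetric it vanishes where $H=\kappa_1+\kappa_2$ does, and so
\begin{equation}\label{eq:FH}
\Lambda^{-1}H\le F\le\Lambda H\qquad\text{when }H\ge0 .
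\end{equation}
Points of $\RR^3$ are written $x=(x',x_3)$, and H\"older norms are parabolic.

The level set method (\cite{CGG}, \cite[Chapters 4 and 5]{G}) produces compact
sets $K_t$ and open sets $U_t\subset K_t$, starting from $K_0$ and its
interior, whose tracks in space-time are closed and open respectively. They
obey the comparison principle, and $M_t=K_t\setminus U_t$ agrees with the
smooth embedded solution while that exists. They solve \eqref{eq:flow} in the
following sense, where $\Phi$ is any smooth function on space-time.
\begin{enumerate}
\item[(B1)] If the restriction of $\Phi$ to $\{x\in K_t,\ t\le t_0\}$ has a
local maximum at $(x_0,t_0)$, then $\Phi_t\ge F(D^2\Phi|_P)$ there for some
plane $P$ orthogonal to $D\Phi$.
\item[(B2)] If the restriction of $\Phi$ to $\{x\notin U_t,\ t\le t_0\}$ has a
local minimum at $(x_0,t_0)$, then $\Phi_t\le F(D^2\Phi|_P)$ there for some
such plane.
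\end{enumerate}

The solution is smooth with positive speed for a short time. Comparison with
its translates, and with shrinking spheres, gives $c_0>0$ such that
\begin{gather}
K_{t+s}+y\subset U_t\qquad\text{if }s>0\text{ and }|y|\le c_0s,\label{eq:speed}\\
x\in U_s\qquad\text{if }B_r(x)\subset K_t\text{ and }s<t+r^2/(4\Lambda).\label{eq:ball}
\end{gather}
Hence there is a Lipschitz function $u$ on $K_0$ with $K_t=\{u\ge t\}$, and
$U_t=\{u>t\}$ is the interior of $K_t$. A point of $M_t$ is \emph{regular} if
$u$ is smooth nearby with $Du\ne0$, and \emph{singular} otherwise. At regular
points $F=1/|Du|\ge c_0$. There is nothing to prove near $t=0$, so constants
may depend on a positive lower bound for $t$, and all scales are understood to
be small compared with that bound.

A graph $x_3=v(x',t)$, with either orientation, moves by \eqref{eq:flow} if
\begin{equation}\label{eq:graph}
v_t=F\big(g^{-1/2}\,D^2v\;g^{-1/2}\big),\qquad g=I+Dv\otimes Dv .
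\end{equation}
This equation is uniformly parabolic when $|Dv|\le1$. We use two facts about it.
\begin{enumerate}
\item[(R1)] The Krylov--Safonov weak Harnack and Harnack inequalities hold for
viscosity supersolutions and solutions \cite{LW}. They apply also to the
difference of two ordered solutions with bounded $C^2$ norms. Taking
differences in time, we see that if the speed of a monotone $C^{2,\alpha}$
solution vanishes at an interior point, then it vanishes at all earlier times.
\item[(R2)] Viscosity solutions of $v_t=F(D^2v)$ in two space variables satisfy
an interior estimate $\|v\|_{C^{2,\alpha}}\le C\sup|v|$. So do viscosity
solutions of \eqref{eq:graph} with $\|Dv\|_{C^\beta}\le1$, for $\alpha>0$ and
$C$ depending on $\beta>0$.
\end{enumerate}
The first part of (R2) is the estimate of \cite[Theorem 5]{A2}. Its proof
applies to viscosity solutions: $v_t$ is H\"older continuous by the
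Krylov--Safonov estimate, and the elliptic theory of Nirenberg and Caffarelli
(see \cite[Chapter 4]{FR}) is then used on each time slice. The second part
follows from the perturbation theorem of \cite[II]{LW}, with $g$ regarded as a
H\"older coefficient. Where the speed is non-zero, Schauder estimates give all
higher derivatives.

\section{Estimate on the area}\label{sec:area}

The starting point is White's observation \cite{W1} that $K_t$ minimizes
perimeter among sets $E$ with $K_t\subset E\subset K_0$. To see this here, let
$E$ be a minimizer. It stays away from $M_0$, because the normals to the smooth
surfaces near $M_0$ form a vector field of positive divergence. Thus
$\partial E$ is a smooth minimal surface outside $K_t$. If $E\ne K_t$, the
minimum $t_0<t$ of $u$ on $\overline E$ is attained on this surface. Let $\Phi$
be the signed distance from $\partial E$ plus $c_0$ times the time. By
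\eqref{eq:speed} we can apply (B2) at time $t_0$, and obtain the contradiction
$c_0\le0$.

For almost every $t$ the set $M_t$ has measure zero, and we write $\mu_t$ for
the perimeter measure of $K_t$. Let $\varphi\ge0$ be Lipschitz with compact
support in $U_0$. Comparison of $K_t$ with $K_t\cup\{\varphi>a\}$ gives
$\mu_t\{\varphi>a\}\le\mathcal H^2(\{\varphi=a\}\setminus K_t)$ for almost
every $a$. By the coarea formula,
\begin{equation}\label{eq:OM}
\int\varphi\,d\mu_t\le\int_{\RR^3\setminus K_t}|D\varphi| .
\end{equation}
The same comparison with balls, and the isoperimetric inequality, show that
$V(r)=|B_r(x)\setminus K_t|$ satisfies $V^{2/3}\le CV'$. Therefore
\begin{equation}\label{eq:density}
|B_r(x)\setminus K_t|\ge cr^3\qquad\text{if }x\notin K_t\text{ and }B_r(x)\subset U_0,
\end{equation}
and this extends to every $t$ by monotonicity.

Perimeter does not see a thin sheet which collapses in a limit. We replace it
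by a quantity which does, using the distance $d(x,t)=\dist(x,K_t)$. Suppose a
smooth function $\psi$ touches $d$ from below at $(x_0,t_0)$, where $d>0$, and
let $y_0$ be a nearest point of $K_{t_0}$. Since $d$ is linear on the segment
from $y_0$ to $x_0$, the gradient $D\psi$ is the unit vector $\nu$ along this
segment, and $\psi_{\nu\nu}\le0$. Since $d$ is non-decreasing in time,
$\psi_t\ge0$. Applying (B1) to $\psi(\cdot+x_0-y_0,\cdot)$ and using
\eqref{eq:FH}, we get $\Lambda\psi_t\ge\Delta\psi$. Thus
$\Delta d\le\Lambda\partial_td$ on $\{d>0\}$ in the viscosity sense, and hence
in distributions. As $\Delta d\le2/d$, the singular part of the measure
$\partial_td$ can be discarded. So for almost every $t$,
\begin{equation}\label{eq:dist}
\Delta d\le\Lambda\dot d\qquad\text{on }\{d>0\},
\end{equation}
where $\dot d\ge0$ is the pointwise time derivative.

Put $\chi_\sigma=\min\{d/\sigma,1\}$. Testing \eqref{eq:dist} with
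$\varphi(\chi_\eta-\chi_\sigma)$, where $0<\eta<\sigma$, gives
\[
\frac1\sigma\int_{\{0<d<\sigma\}}\varphi\le\frac1\eta\int_{\{0<d<\eta\}}\varphi
+\int_{\{0<d<\sigma\}}\big(|D\varphi|+\Lambda\varphi\dot d\big).
\]
Integrate this over a bounded time interval $I$. The term containing $\dot d$
contributes at most $\Lambda\sigma\int\varphi$. If $0<d(x,t)<\eta$ then
$u(x)<t\le\sup_{B_\eta(x)}u$. By dominated convergence and the coarea formula,
the upper limit of the first term on the right as $\eta\to0$ is therefore at most
\[
\int_{\{u\in I\}}\varphi|Du|=\int_I\int\varphi\,d\mu_t\,dt .
\]
Together with \eqref{eq:OM} this gives our main estimate, which is invariant
under parabolic rescaling.

\begin{proposition}\label{prop:area}
For all $\varphi$ and $I$ as above and all $\sigma>0$,
\begin{equation}\label{eq:area}
\int_I\int_{\{0<d<\sigma\}}\Big(\frac\varphi\sigma-|D\varphi|\Big)
\le\int_I\int_{\{d>0\}}|D\varphi|+\Lambda\sigma\int\varphi .
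\end{equation}
\end{proposition}

Taking for $\varphi$ a cut-off function supported in a ball $B_{2R}$, we obtain
\begin{equation}\label{eq:growth}
\int_I\big|\{0<d<\sigma\}\cap B_R\big|\,dt\le C\sigma\big(|I|R^2+\sigma R^3\big).
\end{equation}

A \emph{blow-up sequence} is a sequence
$K^i_t=r_i^{-1}(K_{t_i+r_i^2t}-x_i)$ with $r_i\to0$ and $\inf t_i>0$. After
passing to a subsequence, which we do without comment, the space-time tracks
converge locally in the Hausdorff sense. The limit is the track of a
non-increasing family of closed sets $\hK_t$, $t\in\RR$, called a \emph{limit
flow}. It is a \emph{tangent flow} if $(x_i,t_i)$ is fixed. We write $\hU_t$
and $\hM_t$ for the interior and boundary of $\hK_t$. The distance functions
$d_i$ converge to the distance function $d$ of the limit for all but countably
many $t$, with $d=\infty$ for an empty set.

\begin{proposition}\label{prop:limit}
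Every limit flow satisfies \eqref{eq:area} for all compactly supported
Lipschitz $\varphi\ge0$. Each compact subset of $\hU_t$ lies in $U^i_{t+\eps}$
for some $\eps>0$ and all large $i$.
\end{proposition}

\begin{proof}
By \eqref{eq:growth}, the measure of $\{d=0<d_i\}$ in a bounded region of
space-time has upper limit at most $C\sigma$, for every small $\sigma$. So the
indicator functions of $\{d_i>0\}$ converge in $L^1_{\rm loc}$ to that of
$\{d>0\}$. As $\{d=\sigma\}$ is a null set, \eqref{eq:area} passes to the
limit. If $B_r(x)\subset\hK_t$, it follows that $|B_r(x)\setminus K^i_s|\to0$
for each $s<t$. Then $B_{r/2}(x)\subset K^i_s$ for large $i$ by
\eqref{eq:density}, and \eqref{eq:ball} gives the second claim.
\end{proof}

Consequently the tracks of $M^i_t$ converge to that of $\hM_t$, and limit flows
satisfy (B1), (B2), \eqref{eq:ball} and \eqref{eq:dist}. By a diagonal
argument, any limit of space-time translates and rescalings of a limit flow is
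again a limit flow, and Proposition \ref{prop:limit} applies to this
convergence too. In particular
\[
\hK_{-\infty}=\overline{\textstyle\bigcup_t\hK_t}\qquad\text{and}\qquad
\hK_\infty=\textstyle\bigcap_t\hK_t
\]
are stationary limit flows, and the interior of $\hK_{-\infty}$ is
$\bigcup_t\hU_t$.

By a \emph{slab} we mean a non-empty set $\{a\le\langle x,e\rangle\le b\}$ with
$|e|=1$ and $-\infty\le a\le b\le\infty$. This includes planes, half-spaces and
$\RR^3$. The next two proofs use the logarithmic cut-off familiar from stable
minimal surfaces: $\psi$ equals a constant $A>0$ on $B_R$, vanishes outside
$B_{R^2}$, and is linear in $\log|x|$ in between.

\begin{proposition}\label{prop:static}
A non-empty stationary limit flow is a slab.
\end{proposition}

\begin{proof}
Divide \eqref{eq:area} and \eqref{eq:growth} by $|I|$ and let $|I|\to\infty$.
This removes the time integrals and the last terms. By \eqref{eq:dist},
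$\lambda=-\Delta d$ is a non-negative measure on $\{d>0\}$, and
\[
\int\varphi\chi_\sigma\,d\lambda=\frac1\sigma\int_{\{0<d<\sigma\}}\varphi
+\int\chi_\sigma\langle Dd,D\varphi\rangle .
\]
Take $\varphi=(\psi-d)_+$ and let $\sigma\to0$. Since
$|D\psi-Dd|\le1-\langle D\psi,Dd\rangle+\frac12|D\psi|^2$, we find
\[
\int\varphi\,d\lambda\le\int_{\{d>0\}}\big(|D\varphi|+\langle Dd,D\varphi\rangle\big)
\le\frac12\int_{\{0<d<A\}}|D\psi|^2\le\frac{CA^3}{\log R}.
\]
Letting $R\to\infty$ and then $A\to\infty$ gives $\lambda=0$. A harmonic
function with $|Dd|=1$ is locally affine, so each component of $\{d>0\}$ is an
open half-space.
\end{proof}

\begin{proposition}\label{prop:plane}
If $\hK_{t_0}$ contains a plane, then $\hK_t$ equals the slab $\hK_{-\infty}$
for all $t\le t_0$.
\end{proposition}

\begin{proof}
Let the plane be $\{x_3=0\}$. Take $I\subset(-\infty,t_0)$,
$\varphi=(\psi(x')-|x_3|)_+$ and $e=\operatorname{sign}(x_3)e_3$. Since
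$\chi_\sigma$ vanishes on the plane,
$\int\varphi\langle e,D\chi_\sigma\rangle=\int_{\{\varphi>0\}}\chi_\sigma$.
Subtract this from \eqref{eq:area}, and use
$|D\varphi|\le1+\frac12|D\psi|^2$, to get
\[
\limsup_{\sigma\to0}\int_I\int\varphi\,\big(|D\chi_\sigma|-\langle e,D\chi_\sigma\rangle\big)
\le A|I|\int_{\RR^2}|D\psi|^2 .
\]
The right side tends to zero as $R\to\infty$, so
$|D\chi_\sigma|-\langle e,D\chi_\sigma\rangle\to0$ in $L^1_{\rm loc}$. By
\eqref{eq:growth}, $D\chi_\sigma$ is bounded in $L^1_{\rm loc}$, so its
horizontal part tends to zero by the Cauchy--Schwarz inequality. For almost
every $t<t_0$ the closed set $\hK_t$ is therefore invariant under horizontal
translations up to null sets. Hence $\hU_t=\RR^2\times J_t$ for these $t$, and
then for all $t<t_0$ since $\hU_t=\bigcup_{s>t}\hU_s$.

Applying (B2) to $\pm x_3+\eps t$ shows that the open sets $J_t$ do not shrink.
So $\hU_t$ is the interior of $\hK_{-\infty}$ for every $t<t_0$. By Proposition
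\ref{prop:static}, $\hK_{-\infty}$ is either the closure of its interior or the
given plane. In both cases it lies in $\hK_t$.
\end{proof}

\section{Regularity near stationary limits}\label{sec:reg}

We say that $x\in M_t$ is \emph{$\eps$-flat at scale $r$}, in the direction of
a unit vector $e$, if for all $|s-t|\le r^2$ and $y\in B_r(x)$,
\[
\langle y-x,e\rangle\le-\eps r\ \Longrightarrow\ y\in U_s,\qquad
\langle y-x,e\rangle\ge\eps r\ \Longrightarrow\ y\notin K_s .
\]
The next result is proved by improvement of flatness, in the spirit of Savin
\cite{S}. Proposition \ref{prop:plane} is what rules out additional thin sheets.

\begin{proposition}\label{prop:flat}
There is $\eps_0>0$ with the following property. If $x\in M_t$ is $\eps$-flat
at scale $r$ with $\eps\le\eps_0$, then for $|s-t|<r^2/16$ the set
$K_s\cap B_{r/4}(x)$ is the region below the graph of a smooth solution of
\eqref{eq:graph}, whose scale-invariant $C^{2,\alpha}$ norm is at most $C\eps$.
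\end{proposition}

\begin{proof}
We claim that for some fixed $\theta\in(0,1)$ and all small $\eps$, the point
is $\eps/2$-flat at scale $\theta r$, in a direction within $C\eps$ of $e$.
Consider a sequence with $\eps_i\to0$, normalized so that $(x,t)=(0,0)$, $r=1$
and $e=e_3$. For $z\in\RR^2$ with $|z|<\frac12$, and $|s|<\frac12$, define
\begin{align*}
v_i^+(z,s)&=\max\{y_3-|z-y'|:\ y\in\overline B_{3/4}\cap K^i_s\},\\
v_i^-(z,s)&=\min\{y_3+|z-y'|:\ y\in\overline B_{3/4}\setminus U^i_s\}.
\end{align*}
The set $M^i_s$ lies between the graphs of these functions, which have
Lipschitz constant $1$ in $z$. The extrema are attained on $M^i_s$, within
$3\eps_i$ of $(z,0)$. By (B1), (B2) and translation invariance, $v_i^+$ is a
subsolution and $v_i^-$ a supersolution of \eqref{eq:graph}.

Dilate by a further factor $1/\eps_i$ about any points of $M^i_s$ in this
region. The limit flow lies between two horizontal half-spaces at all times, so
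by Proposition \ref{prop:plane} it is $\{x_3\le0\}$. It follows that
$0\le v_i^+-v_i^-=o(\eps_i)$ uniformly. On any parabolic cylinder we may apply
the weak Harnack inequality to $v_i^--\inf v_i^-$ or to $\sup v_i^+-v_i^+$, as
in the proof of the Krylov--Safonov H\"older estimate. This shows that
$\sup v_i^+-\inf v_i^-$ drops by a fixed factor on a smaller cylinder, up to an
error $o(\eps_i)$. Hence $v_i^\pm/\eps_i$ converge locally uniformly to one
continuous function $v$. It solves $v_t=F(D^2v)$, with $|v|\le1$ and
$v(0,0)=0$. By (R2), $|v-\langle Dv(0,0),z\rangle|\le C\theta^2$ for
$|z|\le\theta$ and $|s|\le\theta^2$. The claim follows on choosing
$C\theta\le\frac14$.

Every point of $M_s\cap B_{r/2}(x)$ with $|s-t|\le r^2/4$ is $4\eps$-flat at
scale $r/2$. Iterating the claim at each such point shows that the sets $M_s$
form the graph of a function whose gradient has $C^\beta$ norm at most $C\eps$,
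where $\theta^\beta=\frac12$. This function is a viscosity solution of
\eqref{eq:graph}, so (R2) applies. It is smooth since its speed is positive by
\eqref{eq:speed}.
\end{proof}

By approximation the $C^{2,\alpha}$ estimate holds also for limit flows. Call
$y\in\hM_t$ a \emph{simple point} if some blow-up of $\hK$ at $(y,t)$ contains
a half-space at time zero. That blow-up is then a stationary half-space, by
\eqref{eq:ball} and Proposition \ref{prop:plane}. So near a simple point,
$M^i_s$ is a single graph which converges in $C^2$, with a uniform
$C^{2,\alpha}$ bound. Any point of $\hM_t$ touched by a ball in $\hK_t$ is simple.

Next we treat collapsing sheets, adapting the expanding hole and sheeting
arguments of \cite{W1}. We need the strong maximum principle in the following form.
\begin{enumerate}
\item[(SM)] Suppose that in an open ball $B$ the sets $\hK_t$,
$t_1<t\le t_2$, lie weakly on one side of a plane $\Pi$, and that $\hK_{t_2}$
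meets $\Pi\cap B$. Then $\Pi\cap B\subset\hK_t$ for $t_1<t<t_2$.
\end{enumerate}
If the side is $\{x_3\le0\}$, this follows by applying (B1) to
$x_3+\eps\phi(x',t)$, where $\phi$ is the usual Hopf barrier and $\eps$ is small.

\begin{proposition}\label{prop:sheets}
Suppose a blow-up sequence converges to a limit flow which is a fixed slab for
$t<0$. Then on each compact subset of $\RR^3\times(-\infty,0)$, all points of
$M^i_t$ are regular for large $i$, and $h\to0$ uniformly.
\end{proposition}

\begin{proof}
If the slab has interior then its boundary points are simple, so assume it is a
plane. Say that $K_t$ is \emph{thin} at $x$ at scale $\ell$ if
$K_t\cap B_{4\ell}(x)$ lies within $\eta\ell$ of a plane through $x$. This
property persists at later times. We can fix $\eta>0$ so that at all small
scales it implies
\begin{equation}\label{eq:hole}
d(x,t)\ge\ell\quad\Longrightarrow\quad d(x,t+\ell^2)\ge2\ell .
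\end{equation}
Otherwise some limit flow would, for $t>0$, lie in a plane within $B_4$ and
miss $B_1$, yet meet $\overline B_2$ at time $1$. This contradicts (SM).

Let $y_i\in M^i_{s_i}$ with $(y_i,s_i)\to(y,s)$ and $s<0$. Let $\ell_i$ be the
infimum of those $a$ for which $K^i_{s_i}$ is thin at $y_i$ at all scales in
$[a,1]$. Then $\ell_i\to0$, and also $d_i(y_i,s/4)\to0$. We claim that for
large $i$,
\begin{equation}\label{eq:stay}
0<d_i(y_i,s/2)\le\ell_i .
\end{equation}
The first inequality follows from \eqref{eq:speed}. If the second fails, fix
$a\in(0,1)$ with $2a^2<|s|/4$ and apply \eqref{eq:hole} repeatedly, starting at
time $s/2$ with $\ell=d_i(y_i,s/2)$. This gives $d_i(y_i,s/4)\ge a$, a
contradiction.

Now rescale about $(y_i,s_i)$ at any scales $\rho_i\to0$ with
$\rho_i\ge\ell_i$. By \eqref{eq:stay} the new limit flow has
$\hK_\infty\neq\emptyset$. By Propositions \ref{prop:static} and
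\ref{prop:plane} it is a stationary slab, with the origin on its boundary. For
$\rho_i=\ell_i$ it is not a plane, because thinness fails at some scale in
$[\ell_i/2,\ell_i]$. The origin is then a simple point, so $y_i$ is regular and
$\ell_i|h|(y_i)\to0$. This proves the first assertion.

If the curvature is unbounded on a compact set, we can choose $(y_i,s_i)$ in a
slightly larger compact set so that $\rho_i=1/|h|(y_i)\to0$ and
$|h|\le2/\rho_i$ within parabolic distance $\rho_i$. Then $\rho_i\ge\ell_i$ for
large $i$. After rescaling, (R2) shows that the sheet through $y_i$ converges
in $C^2$ to part of the boundary of a slab. This is impossible, since $|h|=1$
at the origin. So the curvature is bounded, and the same use of (R2) shows that
it tends to zero.
\end{proof}

\begin{proposition}\label{prop:wait}
If $y\in\hK_{t_2}\setminus\hU_{t_1}$ for some $t_1<t_2$, then $\hK_t$ equals
the slab $\hK_{-\infty}$ for all $t\le t_2$.
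\end{proposition}

\begin{proof}
Suppose first that $y\in\hU_t$ for some $t$, and let $t_*\le t_1$ be the
supremum of such times. Every blow-up of $\hK$ at $(y,t_*)$ contains the origin
at all times, so it is a stationary slab by Propositions \ref{prop:static} and
\ref{prop:plane}. There is then a neighbourhood of $(y,t_*)$ in which $M^i_t$
is regular with uniformly bounded curvature for all large $i$. Otherwise a
diagonal sequence would contradict Proposition \ref{prop:sheets}.

Take $t'$ slightly larger than $t_*$, so that $y\in\hM_{t'}$. The sheets of
$M^i_t$ through points converging to $(y,t')$ converge to a $C^{2,\alpha}$
solution contained in $\hM_t$, on an open time interval containing $t_*$ and
$t'$. Its speed at $(y,t')$ is zero, since otherwise it would sweep out a
neighbourhood of $y$ at times later than $t_*$. By (R1) it passes through $y$
at some time before $t_*$. This contradicts the definition of $t_*$.

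Thus $y$ is not in $\bigcup_t\hU_t$, so it lies on a boundary plane of the slab
$\hK_{-\infty}$. By (SM) this plane lies in $\hK_t$ for all $t<t_2$, and
Proposition \ref{prop:plane} applies.
\end{proof}

\section{Estimate on the inscribed radius}\label{sec:inscribed}

Collapsing can now be excluded. As in \cite{W1}, the reason is the Harnack
inequality for the distance between two sheets.

\begin{proposition}\label{prop:noslab}
No stationary limit flow is a plane or a slab of finite width.
\end{proposition}

\begin{proof}
After a further rescaling we may suppose that a blow-up sequence, with
$x_i\in K_{t_i}$, converges to a stationary plane. Fix a small $r_0>0$, and for
$r\le r_0$ define
\[
q_i(r)=r^{-1}\sup\{a:\ B_a(y)\subset K_{t_i-r^2}\text{ for some }y\text{ with }|y-x_i|\le r\}.
\]
Then $q_i(r_i)\to0$, while $q_i(r)\ge c_0r$ by \eqref{eq:speed}. Choose
$\rho_i\in[r_i,r_0]$ with $q_i(\rho_i)\le2\inf_{[r_i,r_0]}q_i$. Both
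$q_i(\rho_i)$ and $\rho_i$ tend to zero. Rescale about $(x_i,t_i)$ at scale
$\rho_i$. The limit has $0\in\hK_0$ and $\hU_{-1}\cap B_1=\emptyset$. By
Proposition \ref{prop:wait} it is a plane for $t\le0$, say $\{x_3=0\}$.

Fix $L\ge2$. By Proposition \ref{prop:sheets}, in the region $|x'|<4L$,
$|x_3|<4L$, $-4L^2<t<-\frac12$, the set $K^i_t$ is a finite union of layers
$\{v^-\le x_3\le v^+\}$. The functions $v^\pm$ solve \eqref{eq:graph} and tend
to zero in $C^2$. The thickness $w=v^+-v^->0$ solves a uniformly parabolic
linear equation, with no zero order term and with first order coefficients
tending to zero. Choose the layer containing a ball which realizes
$q_i(L\rho_i)$. For large $i$ the Harnack inequality gives
\[
2L\,q_i(L\rho_i)\le\sup_{|x'|\le L}w(x',-L^2)\le Cw(0,-1)\le3C\,q_i(\rho_i),
\]
with $C$ independent of $L$. For $L>3C$ this contradicts the choice of $\rho_i$.
\end{proof}

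The slab in Proposition \ref{prop:wait} is therefore a half-space, and by
\eqref{eq:ball} it never moves. So every non-stationary limit flow satisfies
\begin{equation}\label{eq:strict}
\hK_t\subset\hU_s\qquad\text{for all }s<t .
\end{equation}
By (R1) its speed is positive at every simple point, and the convergence there
is smooth.

For a regular point $x\in M_t$ let $\varrho$ be the radius of the largest ball
in $K_t$ touching $M_t$ at $x$. Suppose $F\varrho\to0$ along a sequence of
regular points. Then $\varrho\to0$, and we rescale to make $\varrho=1$. In the
limit the origin is a simple point with zero speed, so the limit is a
stationary half-space. But then $M^i_0\cap B_{10}$ is a single graph tending to
zero in $C^2$, so $\varrho\ge2$. This contradiction shows that $F\varrho$ has a
positive lower bound.

It follows that for some $\delta>0$ every regular point is $\eps_0$-flat at
scale $\delta/F$. Indeed, rescaling at scales $\delta_i/F$ with $\delta_i\to0$
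gives limits which contain a half-space at time zero, and hence are stationary
half-spaces. Proposition \ref{prop:flat} now bounds the $C^{2,\alpha}$ norm at
scale $1/F$. On a smaller parabolic ball of comparable radius the speed stays
above half of its central value, so Schauder estimates apply there. After
decreasing $\delta$ we have:

\begin{proposition}\label{prop:est}
Every regular point is touched from both sides by balls of radius $\delta/F$,
and satisfies $|\nabla^kh|\le C_kF^{k+1}$ and $|D^2u|\le C$. For each $N$ the
set of regular points with $F\le N$ is compact.
\end{proposition}

\section{The pinching ratio and convexity}\label{sec:convex}

Consider $G=\kappa_1/\kappa_2$ on a smooth solution with $F>0$, near a point
where $G\le0$. The computation of \cite[Section 3]{A1} uses only the
homogeneity of $F$ and $G$ and the Codazzi identity. In a principal frame it gives
\begin{equation}\label{eq:G}
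\frac{\partial G}{\partial t}=\dot F^{ij}\nabla_i\nabla_jG+\langle X,\nabla G\rangle
+\frac{2F}{\kappa_2^2(\kappa_2-\kappa_1)}\Big((\nabla_1h_{22})^2+(\nabla_2h_{11})^2\Big)
\end{equation}
for a locally bounded vector field $X$. No second derivatives of $F$ appear in
the last term because, modulo $\nabla G$, the pair
$(\nabla_ih_{11},\nabla_ih_{22})$ is a multiple of $(\kappa_1,\kappa_2)$, and
both $F$ and $G$ are affine along rays.

If $G$ has a local minimum in space-time, the strong maximum principle shows
that $G$ is constant nearby at earlier times. Then
$\nabla_1h_{22}=\nabla_2h_{11}=0$. By the Codazzi identity the principal frame
is parallel, so the Gauss curvature vanishes. We record the conclusion:

\begin{proposition}\label{prop:pinch}
On a smooth solution with $F>0$, if $\kappa_1/\kappa_2$ has a non-positive
space-time local minimum at $(x,t)$, then $\kappa_1=0$ and $\nabla_1h_{22}=0$
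near $x$ at time $t$.
\end{proposition}

Let $m$ be the lower limit of $\kappa_1/\kappa_2$ over regular points as
$F\to\infty$. Take a sequence which attains it, and rescale to make $F=1$. By
Section \ref{sec:inscribed} the convergence is smooth near the origin, and in
the limit $\kappa_1/\kappa_2$ has the local minimum $m$ there. Hence $m\ge0$,
which is the estimate
\begin{equation}\label{eq:convex}
\kappa_1\ge-\eps F-C_\eps .
\end{equation}
By the last part of Proposition \ref{prop:est}, a negative infimum of
$\kappa_1/\kappa_2$ over all regular points is attained, and by Proposition
\ref{prop:pinch} this can happen only at $t=0$. So the pinching estimate of
\cite{A1} persists through singularities in the form
\begin{equation}\label{eq:pinch}
\kappa_1/\kappa_2\ge m_0:=\min\big\{0,\ \min_{M_0}\kappa_1/\kappa_2\big\}>-1 .
\end{equation}

\begin{proposition}\label{prop:structure}
Let $\hK$ be a non-stationary limit flow. Then each $\hK_t$ is convex. If
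$\hU_t\ne\emptyset$, then all points of $\hM_t$ are simple, so $\hM_t$ is smooth
with $F>0$ and satisfies the estimates of Proposition \ref{prop:est}.
\end{proposition}

\begin{proof}
Let $x\in\hU_t$, and let $y$ be a nearest point of $\hM_t$. Then $y$ is simple,
and $h\ge0$ near $y$ by \eqref{eq:convex}. So $\dist(\cdot,\hM_t)$ is bounded
above near $x$ by an affine function which agrees with it at $x$. The distance
is therefore concave on each segment in $\hU_t$, and is least at an endpoint.
It follows that the set of points which can be joined to $x$ by a segment in
$\hU_t$ is open and closed in $\hU_t$. Thus the components of $\hU_t$ are convex.

Let $p,q\in\hU_t$. Since $\bigcup_s\hU_s$ is the interior of a slab, the
segment $[p,q]$ lies in $\hU_s$ for some $s\le t$. The set of such $s$ is open
in $(-\infty,t]$. It is also closed, because for such $s$ the set $\hU_s$
contains the convex hull of two fixed balls about $p$ and $q$. Hence $\hU_t$ is
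convex, and by \eqref{eq:strict} so is $\hK_t=\bigcap_{s<t}\hU_s$.

To exclude corners we use a cone argument as in \cite{HK}. Let
$\hU_t\neq\emptyset$ and $y\in\hM_t$. By Proposition \ref{prop:limit}, a blow-up
at $(y,t)$ equals the tangent cone of $\hK_t$ at time zero. If this cone is not
a half-space, the blow-up is non-stationary. Some boundary point $z\ne0$ of the
cone is touched by an interior ball, so near $(z,0)$ the blow-up is smooth and
convex with $F>0$. The radial principal curvature at $z$ is zero, so
$\nabla_1h_{22}=0$ by Proposition \ref{prop:pinch}. But on a cone
$\nabla_1h_{22}=-\kappa_2/|z|\ne0$.
\end{proof}

\section{Classification and convergence}\label{sec:class}

Let $\hK$ be a non-stationary limit flow. If one of its slices contains a ray
in the direction $e$, then
\begin{equation}\label{eq:ray}
\hK_t+se\subset\hK_t\qquad\text{for all }s\ge0\text{ and all }t .
\end{equation}
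Indeed, a closed convex set has this property as soon as it contains such a
ray. The property passes to earlier times and to increasing limits of times. If
it holds when $\hU_t\ne\emptyset$, then sliding a ball along the ray and using
\eqref{eq:ball} shows that it holds slightly later. If $\hU_t=\emptyset$, the
later slices are empty.

So either all slices are compact, or \eqref{eq:ray} holds with $e=e_3$, say. In
the compact case the set $\{\kappa_1=0\}$ is open and closed in $\hM_t$ by
Proposition \ref{prop:pinch}, and hence empty. The surfaces are strictly
convex, and they contract to a round point by \cite[Theorem 1]{A1}.

In the non-compact case there are two possibilities, according to whether some
non-empty slice has empty interior. Put $b=F(0,1)$. The first is treated by
translating to infinity, following Wang \cite{XW} and Lynch \cite{L}.

\begin{proposition}\label{prop:cyl}
If a limit flow satisfies \eqref{eq:ray} with $e=e_3$, and $0\in\hK_0$ and
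$\hU_0=\emptyset$, then $\hK_t=\{|x'|^2\le-2bt\}$.
\end{proposition}

\begin{proof}
The translates $\hK-je_3$ increase to a limit flow $K'\supset\hK$. At time zero
$K'$ contains the $x_3$-axis and has empty interior. Thus $K'_t=D_t\times\RR$
for convex sets $D_t$. These are bounded, since otherwise a second translation
would give a limit flow which is a plane at time zero, contrary to Propositions
\ref{prop:plane} and \ref{prop:noslab}. The curves $\partial D_t$ move with $b$
times their curvature. By \cite{DHS}, a closed convex ancient solution of the
curve shortening flow is a family of circles or of Angenent ovals. The ovals
sweep out a strip, which Proposition \ref{prop:noslab} excludes. Hence
$K'_t=\{|x'|^2\le-2bt\}$.

Suppose $\hK_{t_1}\ne K'_{t_1}$ for some $t_1<0$. By the strong maximum
principle for smooth solutions, $\hK_{t_1}$ lies in the interior of $K'_{t_1}$. Let
\[
\Phi=|x'|^2+2bt+\eps\phi,\qquad\phi=e^{-2\Lambda t}\cos x_3 ,
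\]
on the part of the track of $\hK$ where $t_1\le t\le0$ and $|x_3|\le\pi/2$. For
small $\eps>0$ we have $\Phi\le0$ where $t=t_1$ or $|x_3|=\pi/2$, while
$\Phi(0,0)>0$. So (B1) applies at a maximum point, where $\phi>0$. The
restriction of $D^2\Phi$ to any plane has eigenvalues at least $-\eps\phi$ and
$2$. Therefore
\[
2b-2\Lambda\eps\phi\ge F(-\eps\phi,2)\ge2b-\Lambda\eps\phi ,
\]
which is a contradiction.
\end{proof}

\begin{proposition}\label{prop:bowl}
If a non-stationary limit flow satisfies \eqref{eq:ray} with $e=e_3$, and each
non-empty slice has interior points, then it is a bowl.
\end{proposition}

\begin{proof}
In this proof $u$ denotes the arrival time of $\hK$, normalized by $u(0)=0$. It
is smooth, with $Du\ne0$, $|D^2u|\le C$ and $\partial_3u\ge0$. Rescale about
the origin at scales $R\to\infty$. The rescaled speed at the origin tends to
infinity, so by Proposition \ref{prop:structure} any limit has empty interior
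at time zero. By Proposition \ref{prop:cyl} the limit is the cylinder. Thus $u$
is defined on all of $\RR^3$, and
\begin{equation}\label{eq:blowdown}
R^{-2}u(Rx)\to-|x'|^2/(2b)
\end{equation}
locally uniformly, and smoothly away from the axis.

The speed and the normal components of Killing fields solve the linearized flow
$f_t=\dot F^{ij}\nabla_i\nabla_jf+\dot F^{ij}h_{ik}h_{kj}f$. Taking quotients,
we see that the derivative of $u$ along any Killing field solves
$\mathcal Lw=0$, where
\[
\mathcal L=\partial_t-\dot F^{ij}\nabla_i\nabla_j-2\dot F^{ij}(\nabla_i\log F)\nabla_j .
\]
On the shrinking cylinder, with axial coordinate $z$ and angle $\vartheta$,
this equation becomes
\begin{equation}\label{eq:cyl}
W_t=aW_{zz}+\frac{W_{\vartheta\vartheta}}{2|t|},\qquad
a=\frac{\partial F}{\partial\kappa_1}(0,1),\quad t<0 .
\end{equation}
The $k$-th Fourier coefficient of a solution is $|t|^{k^2/2}$ times a solution
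of the heat equation $V_t=aV_{zz}$.

\smallskip
\emph{Step 1: a barrier.} By Proposition \ref{prop:est},
\[
\mathcal L(1/F)=-\dot F^{ij}h_{ik}h_{kj}/F\le-cF,\qquad|\mathcal Lx_3|\le CF,
\qquad|\nabla(1/F)|\le C .
\]
For large $A$ the functions $\pm x_3-A/F$ are therefore supersolutions with
bounded gradient. For large $N$ and every $R>0$ it follows that
\[
\phi=\cosh\Big(\frac{x_3}R\Big)\exp\Big(\frac{Nt}{R^2}-\frac A{RF}\Big)
\]
satisfies $\mathcal L\phi\ge0$. Let $Z(R,L)=\{u\ge-R^2,\ |x_3|\le LR\}$, where
$L\ge1$. For fixed $L$ and large $R$, \eqref{eq:blowdown} and convexity show
that this set is compact, that $|u|\le R^2$ on it, and that the inscribed
radius at its points is at most $2\sqrt b\,R$. Hence $1/F\le CR$ on $Z(R,L)$,
with $C$ independent of $L$. So $\phi\ge ce^L$ where $|x_3|=LR$, and
$\phi\le C$ on $Z(R,1)$. If $\mathcal Lw=0$, the maximum principle gives
\begin{equation}\label{eq:osc}
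\osc_{Z(R,1)}w\le\osc_{Z(R,L)\cap\{u=-R^2\}}w+Ce^{-L}\osc_{Z(R,L)}w .
\end{equation}

\emph{Step 2: the flow translates.} Let $w=\partial_3u-\inf\partial_3u\ge0$,
and suppose $w\not\equiv0$. The function $\omega(R)=\max_{Z(R,1)}w$ is
non-decreasing, and at most $CR$ for large $R$. We can therefore choose
$R_j\to\infty$ with $\omega(LR_j)\le2L^2\omega(R_j)$ for all $L\ge1$. The
functions $w(R_jx)/\omega(R_j)$ converge smoothly away from the axis to a
solution of \eqref{eq:cyl} with
\[
0\le W\le C(1+z^2+|t|).
\]
The mean of $W$ over $\vartheta$ is an ancient solution of the heat equation
with quadratic growth, hence a combination of $1$, $z$ and $z^2+2at$. Being
non-negative, it is constant. As $W\ge0$, all other Fourier coefficients are
then bounded. The corresponding functions $V$ tend to zero uniformly as
$t\to-\infty$, and so vanish. Thus $W$ is constant, and \eqref{eq:osc} gives
\[
\osc_{Z(R_j,1)}w\le\big(o(1)+CL^2e^{-L}\big)\,\omega(R_j)
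\]
for each fixed $L$. The sets $Z(R_j,1)$ exhaust $\RR^3$ and $\inf w=0$, so the
left side is $\omega(R_j)-o(1)$. This is a contradiction for large $L$.

Therefore $u=\gamma x_3+v(x')$ for a constant $\gamma\ge0$. By
\eqref{eq:blowdown} $v$ has a maximum point, so $\gamma>0$ because $Du\ne0$.
The surfaces are entire graphs moving by translation. We move the origin so
that $Dv(0)=0$ and $v(0)=0$.

\smallskip
\emph{Step 3: rotational symmetry.} As in \cite{H}, consider the rotation
function $w=x_1\partial_2v-x_2\partial_1v$. It satisfies $|w|\le C|x'|^2$, and
$\mathcal Lw=0$ is now an elliptic equation on $\RR^2$ without zero order term.
Suppose $w\not\equiv0$. By the theorem of Hartman and Wintner \cite{HW}, after
a linear change of variables $w$ is asymptotic at the origin to a homogeneous
harmonic polynomial, here of degree at least two. So at least four regions of
alternating sign meet at the origin. By the maximum principle each reaches the
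boundary of the disc $\{v\ge-R^2\}$. By the Jordan curve theorem, $w$ has at
least four zeros on each curve $\{v=-R^2\}$.

Now let $\omega(R)$ be the maximum of $|w|$ on this curve, which is also its
maximum on the disc. Choose $R_j\to\infty$ with
$\omega(LR_j)\le2L^3\omega(R_j)$ for $L\ge1$. Then $w(R_jx)/\omega(R_j)$
converges smoothly away from the axis to a solution $W(\vartheta,t)$ of
\eqref{eq:cyl} with $\max|W(\cdot,-1)|=1$ and $|W|\le C(1+|t|)^{3/2}$. Its
$k$-th Fourier coefficient is a multiple of $|t|^{k^2/2}$, and so vanishes for
$k\ge2$. Thus $W(\cdot,-1)=c_1+c_2\cos(\vartheta-\vartheta_0)\not\equiv0$. Any
function sufficiently close to this in $C^2$ has at most two zeros, a
contradiction. Hence $w\equiv0$.
\end{proof}

We can now complete the proof of Theorem \ref{thm:main}. Part (ii) follows from
Propositions \ref{prop:static}, \ref{prop:noslab} and \ref{prop:structure} and
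the results of this section.

Consider a tangent flow at a singular point $x$. The origin is not a simple
point, so the flow is non-stationary and $\hU_0=\emptyset$. If it is
non-compact, it is a cylinder by Proposition \ref{prop:cyl}. If it is compact,
then at some earlier time $x$ lies in an isolated component of $K_t$ which is
smooth and strictly convex. By the comparison principle this component evolves
as the classical solution, which by \cite[Theorem 1]{A1} stays smooth until it
contracts to a round point. That point must be $x$, and the tangent flow is a
sphere.

Fix $\eta\in(0,1)$. A sphere or cylinder is approached smoothly for $t<0$ and
is empty for $t>0$. So at each singular point and for all small $r$, the
singular points within parabolic distance $r$ can be covered by $C/\eta$
parabolic balls of radius $\eta r$, where $C$ is an absolute constant. Iterate
this on the set of singular points for which it holds for all $r\le1/k$, take
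the union over $k$, and let $\eta\to0$. This shows that the singular set has
parabolic dimension at most $1$.

Finally, $|Du|=1/F$ tends to zero at singular points and $|D^2u|\le C$ at
regular points, by Proposition \ref{prop:est}. So $Du$, extended by zero, is
Lipschitz. Since the singular set has measure zero, $u\in C^{1,1}$ and its
critical set $S$ is the singular set. Parts (iii) and (iv) are now proved, and
part (i) is Proposition \ref{prop:est} together with \eqref{eq:convex}.

\section{Remarks on the class of speeds}\label{sec:remarks}

Let $M_0$ be mean-convex, and let $m_0$ be as in \eqref{eq:pinch}. Suppose $F$
is given only on an open symmetric cone containing all non-zero pairs with
$m_0\kappa_2\le\kappa_1\le\kappa_2$, and is smooth, symmetric, positive and
homogeneous of degree one there, with positive derivatives. In terms of $H$ and
$D=\kappa_2-\kappa_1$, the curve $\{F=1\}$ is the graph $H=\gamma(D)$ of an
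even function. Near the closed cone just described it satisfies
\[
\gamma>0,\qquad|\gamma'|<1,\qquad\gamma>D\gamma' .
\]
Cut $\gamma'$ off to zero over a short interval just outside that cone. This
extends $\gamma$ to $\RR$ and keeps the three inequalities. It defines a speed
on $\{H>0\}$ which is a multiple of $H$ near $\{H=0\}$, and the odd extension
of this speed satisfies the hypotheses of Theorem \ref{thm:main}. By
\eqref{eq:pinch} the resulting surfaces move with the original speed at every
regular point, before and after singularities. In this sense the theorem covers
all speeds of degree one.

For speeds which are not odd, mean convexity cannot be weakened to positivity
of $F$. It is observed in \cite[Section 2]{ALM1} that for $F=H+|h|$, on the
cone $\{\kappa_2>0\}$, two nearby saddle-shaped sheets can cross while the
solution is still smooth.

Two questions are not settled here. We do not show that the axis of a
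cylindrical tangent flow is unique. Nor do we classify the compact limits in
part (ii). If the times $t_i$ do not exceed the first singular time, then a
compact limit comes from one of finitely many components, and is a round sphere
by \cite{A1}. At later times, non-round compact limits arising from infinitely
many small convex components are not excluded.

\end{document}
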